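\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PSD}{\mathrm{PSD}}
\newcommand{\tmin}{\odot}
\newcommand{\tmax}{\circledast}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Entangleability of cones in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Barker's conjecture in all dimensions: the minimal and maximal tensor products of two compact convex sets are equal if and only if one of the sets is a Choquet simplex. More generally, we settle the question for arbitrary generating cones in real vector spaces. The finite-dimensional case is due to Aubrun, Lami, Palazuelos and Pl\'avala. Our result is quantitative, and in this form it is new in finite dimension as well. For a suitable choice of units, any two non-classical cones violate the CHSH inequality by an absolute margin. If one of them is the cone over a square, the violation reaches Tsirelson's value $2\sqrt2$, and this constant is optimal.
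\end{abstract}

\maketitle

\section{Introduction}

Two convex cones $\C$ and $\C'$ have a smallest and a largest natural tensor product. The minimal one, $\C \tmin \C'$, is generated by the products of positive vectors. The maximal one, $\C \tmax \C'$, is cut out by the products of positive functionals. The pair $(\C,\C')$ is called \emph{nuclear} if the two agree up to closure, and \emph{entangleable} otherwise.

Namioka and Phelps~\cite{NP} studied these products in 1969 for the cones of positive affine functions on compact convex sets. They showed that a Choquet simplex forms a nuclear pair with every compact convex set, and that only simplices form a nuclear pair with the square. Barker~\cite{Barker76,Barker81} conjectured that a nuclear pair of finite-dimensional cones always contains a simplicial cone. This was proved by Aubrun, Lami, Palazuelos and Pl\'avala~\cite{ALPP}, who pointed out that their methods are tied to finite dimension. The infinite-dimensional problem was raised by Aubrun in 2024 and is recorded as an open conjecture by Musat and R{\o}rdam~\cite[Section 2]{MR}, who solved it for state spaces of $C^*$-algebras.

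We prove the conjecture in full. The cones are only required to be generating: we need no topology and no order unit, and the cones may have no extreme rays. The argument does not rely on the finite-dimensional theorem, of which it gives a new proof.

We also show that entangleability is never marginal. If neither cone is classical, some positive bilinear form gives the Clauser--Horne--Shimony--Holt (CHSH) expression a value above $2+10^{-4}$, whereas nuclear pairs obey the bound $2$. The argument of~\cite{ALPP} guarantees only the value $2$, and concludes by analysing the equality case. When one cone is the cone over a square we obtain the optimal constant $2\sqrt2$, which is a sharp quantitative form of the Namioka--Phelps theorem. As an application, we bound the entanglement available to two state spaces from below in terms of their non-classicality, independently of the dimension. Such a bound was proposed in~\cite{ALP}, and proved there for centrally symmetric state spaces.

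Two questions remain open. First, we do not know the best constant in place of $2+10^{-4}$, although we show that it is smaller than $2\sqrt2$. Second, the units in our CHSH inequality are chosen to suit the cones, which in physical terms means that local filtering is allowed. We do not decide whether a Bell inequality can always be violated with prescribed units, as asked in~\cite{ALP}.

\section{Notation and statement of the main results}

\subsection{Convex cones}

Vector spaces are real and of arbitrary dimension. By a \emph{cone} we mean a convex cone $\C$ which generates its ambient space $V$, so that $V=\C-\C$. We write $a \leq b$ if $b-a \in \C$, and $u \geq \pm b$ if both $u \geq b$ and $u \geq -b$. The \emph{dual cone} $\C^*$ consists of all linear functionals that are nonnegative on $\C$. It orders the space
\[ V^\sim = \C^*-\C^* . \]
If $\rho \geq \pm x$ in $V^\sim$ and $u \geq \pm b$ in $V$, then expanding $(\rho+x)(u \mp b)+(\rho-x)(u \pm b) \geq 0$ gives
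\begin{equation} \label{eq:basic} |x(b)| \leq \rho(u). \end{equation}

We call $\C$ \emph{classical} if $V^\sim$ is a vector lattice. A finite-dimensional proper cone (that is, a closed cone containing no line) is classical if and only if it is isomorphic to $\R_+^n$; see~\cite{AT}. If $K$ is a compact convex set and $A(K)$ is the space of continuous affine functions on $K$, then the cone $A(K)^+$ is classical if and only if $K$ is a Choquet simplex.

A \emph{kite} is a triple $(f,h,b)$ in $V$ such that $f,h \geq 0$ and $f+h \geq \pm b$. If $(f,h,b)$ is a basis of $\R^3$, the vectors $f$, $h$, $f+h\pm b$ generate the cone over a square, denoted by $\C_\square$. A \emph{fan} is a triple $(\sigma,\tau,x)$ in $V^\sim$ such that $\sigma \geq \pm x$ and $\tau \geq \pm x$. When $\C$ is classical, \eqref{eq:basic} shows that every kite and every fan satisfy
\begin{equation} \label{eq:classical} x(b) \leq |x|(f+h) \leq \sigma(f)+\tau(h). \end{equation}

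\subsection{Entangleability and the CHSH constant}

Given cones $\C \subset V$ and $\C' \subset V'$, let $\C \tmin \C'$ be the convex hull of $\{a \otimes a' : a \in \C,\ a' \in \C'\}$, and set
\[ \C \tmax \C' = \{ z \in V \otimes V' : (\rho \otimes \rho')(z) \geq 0 \text{ for all } \rho \in \C^*,\ \rho' \in (\C')^* \}. \]
A bilinear form $\omega$ on $V \times V'$ is \emph{positive} if it is nonnegative on $\C \times \C'$. The pair $(\C,\C')$ is \emph{nuclear} if every positive form, seen as a functional on $V \otimes V'$, is nonnegative on $\C \tmax \C'$. For finite-dimensional proper cones, $\C \tmin \C'$ is closed and the condition reads $\C \tmin \C' = \C \tmax \C'$, as in~\cite{ALPP}.

\begin{theorem} \label{thm:main}
A pair of cones $(\C,\C')$, of arbitrary dimensions, is nuclear if and only if at least one of the two cones is classical.
\end{theorem}

We deduce the hard direction from a quantitative statement. Let $\beta(\C,\C')$ be the smallest $\beta \geq 2$ such that
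\begin{equation} \label{eq:CHSH}
\omega(a_1,a_1')+\omega(a_1,a_2')+\omega(a_2,a_1')-\omega(a_2,a_2') \leq \beta\, \omega(u,u')
\end{equation}
for every positive form $\omega$, whenever $u \geq \pm a_i$ in $V$ and $u' \geq \pm a_i'$ in $V'$ for $i=1,2$. This number is symmetric in the two cones and is at most $4$. The CHSH inequality~\cite{CHSH} says that~\eqref{eq:CHSH} holds with $\beta=2$ when $\omega$ is a product of positive functionals. Hence $\beta(\C,\C')=2$ for every nuclear pair.

\begin{theorem} \label{thm:gap}
Let $\C$ and $\C'$ be non-classical cones. Then
\[ \beta(\C,\C') > 2+10^{-4} \qquad \text{and} \qquad \beta(\C,\C_\square) \geq 2\sqrt2 . \]
\end{theorem}

For cones over centrally symmetric convex bodies, the second inequality follows from the known bound $\sqrt2$ on the ratio of the projective and injective norms on $\ell_\infty^2 \otimes Y$~\cite{XOR}. The next proposition shows that the second inequality is sharp, and that $2\sqrt2$ is not admissible in the first. Here $\mathcal{L} \subset \R^3$ is the cone over a disc. The first assertion is a form of Tsirelson's bound~\cite{Tsirelson}.

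\begin{proposition} \label{prop:sharp}
We have $\beta(\C,\mathcal{L}) \leq 2\sqrt2$ for every cone $\C$. The inequality is strict if $\C$ is the cone over a regular pentagon.
\end{proposition}

\subsection{Consequences of Theorems~\ref{thm:main} and~\ref{thm:gap}}

\subsubsection{Compact convex sets}

The maximal tensor product $K \otimes^* K'$ of two compact convex sets is the set of positive forms $\omega$ on $A(K) \times A(K')$ with $\omega(1,1)=1$. The minimal one, $K \otimes_* K'$, consists of those forms which are also nonnegative on $A(K)^+ \tmax A(K')^+$. It is the closed convex hull of the product states~\cite{NP,MR}. A nonzero positive form satisfies $\omega(1,1)>0$, so Theorem~\ref{thm:main} gives the conjecture stated in~\cite{MR}.

\begin{corollary}
Two compact convex sets satisfy $K \otimes_* K' = K \otimes^* K'$ if and only if $K$ or $K'$ is a Choquet simplex.
\end{corollary}

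\subsubsection{Operator systems}

The space $A(K)$ carries two extremal operator system structures~\cite{PTT}. Their cones at matrix level $n$ are $A(K)^+ \tmax \PSD_n$ and the closure of $A(K)^+ \tmin \PSD_n$ for the order unit norm, where $\PSD_n$ is the cone of positive semidefinite matrices. By the Hahn--Banach theorem, these cones agree exactly when $(A(K)^+,\PSD_n)$ is nuclear.

\begin{corollary}
If $K$ is not a Choquet simplex, the two extremal operator system structures on $A(K)$ differ at every level $n \geq 2$.
\end{corollary}

\subsubsection{Approximate compatibility}

A state space on which all two-outcome measurements are pairwise compatible is a simplex~\cite{Plavala,Kuramochi}. Compatibility is the case $\beta=2$ of the condition below. If the unit is allowed to vary, an approximate version is enough.

\begin{corollary} \label{cor:approx}
Let $\beta<2\sqrt2$. Suppose that whenever $u \geq \pm a_1$ and $u \geq \pm a_2$, there are $p_1,p_2 \in V$ with
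\begin{equation} \label{eq:compat} p_1 \geq \pm(a_1+a_2), \qquad p_2 \geq \pm(a_1-a_2), \qquad p_1+p_2 \leq \beta u . \end{equation}
Then $\C$ is classical. This is false for $\beta=2\sqrt2$.
\end{corollary}

\begin{proof}
The left-hand side of~\eqref{eq:CHSH} is at most $\omega(p_1+p_2,u')$, so~\eqref{eq:compat} implies~\eqref{eq:CHSH}. Thus $\beta(\C,\C_\square)<2\sqrt2$, and Theorem~\ref{thm:gap} applies. We show in Section~\ref{sec:last} that $\mathcal{L}$ satisfies~\eqref{eq:compat} with $\beta=2\sqrt2$.
\end{proof}

\subsubsection{A dimension-free bound on entanglement}

For a compact convex set $K$, let $\nu(K)$ be the supremum of $x(b)-\sigma(f)-\tau(h)$ over all kites in $A(K)$ with $f+h \leq 1$ and all fans with $\sigma(1),\tau(1) \leq 1$. By~\eqref{eq:classical} and Remark~\ref{rem:violation} below, $\nu(K)=0$ exactly when $K$ is a Choquet simplex. Set
\[ E(K,K') = \sup \{ -\omega(z) : \omega \in K \otimes^* K',\ z \in A(K) \otimes A(K'),\ 0 \leq z \leq 1 \text{ on } K \times K' \}. \]
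This is a lower bound for the largest entanglement robustness in $K \otimes^* K'$. Indeed, if $\zeta$ and $\omega+\zeta$ are nonnegative multiples of elements of $K \otimes_* K'$, then $\zeta(1 \otimes 1) \geq \zeta(z) \geq -\omega(z)$. The following is therefore a relation of the kind proposed in~\cite{ALP}.

\begin{corollary} \label{cor:stability}
For every $\nu_0>0$ there is $E_0>0$ such that $E(K,K') \geq E_0$ for all compact convex sets with $\nu(K) \geq \nu_0$ and $\nu(K') \geq \nu_0$.
\end{corollary}

\subsection{Sketch of proof and organisation of the paper}

As in~\cite{ALPP}, we characterise the non-classical cones by a local property, and then turn two copies of that property into a violation of~\eqref{eq:CHSH}. The property used in~\cite{ALPP} is obtained from the facial structure of the cone. Ours is an approximate one, and is obtained from the curvature of a concave function.

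\begin{definition}
A cone $\C \subset V$ has the \emph{hyperbola property} if, for every finite set $R \subset (0,\infty)$ and every $c>1$, there exist a kite $(f,h,b)$, an element $x \in V^\sim$ with $x(b)=1$, and elements $\rho_r \geq \pm x$ of $V^\sim$ such that
\[ \rho_r(f) \leq \frac{cr}{2} \qquad \text{and} \qquad \rho_r(h) \leq \frac{c}{2r} \qquad \text{for all } r \in R. \]
\end{definition}

The model is $\PSD_2$ with the trace pairing, where one can take
\[ f=\begin{pmatrix}1&0\\0&0\end{pmatrix}, \quad h=\begin{pmatrix}0&0\\0&1\end{pmatrix}, \quad b=2x=\begin{pmatrix}0&1\\1&0\end{pmatrix}, \quad \rho_r=\frac12\begin{pmatrix}r&0\\0&1/r\end{pmatrix}. \]

\begin{remark} \label{rem:violation}
Take $R=\{1/2,2\}$ and $c<2$. The fan $(\rho_{1/2},\rho_2,x)$ then violates~\eqref{eq:classical}. In particular, a cone with the hyperbola property is not classical.
\end{remark}

\begin{theorem} \label{thm:hyperbola}
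A cone is non-classical if and only if it has the hyperbola property.
\end{theorem}

\begin{theorem} \label{thm:violation}
If $\C$ and $\C'$ have the hyperbola property, then $\beta(\C,\C')>2+10^{-4}$ and $\beta(\C_\square,\C') \geq 2\sqrt2$.
\end{theorem}

These two results give Theorem~\ref{thm:gap}, and with it the hard direction of Theorem~\ref{thm:main}. The other direction is due to Namioka and Phelps in the presence of order units. We check that it holds in our setting.

\begin{proof}[Proof of the easy direction in Theorem~\ref{thm:main}]
Let $\C$ be classical, let $\omega$ be a positive form, and let $z=\sum_i a_i \otimes a_i' \in \C \tmax \C'$. Choose $u'$ with $u' \geq \pm a_i'$ for all $i$, and put $x_i=\omega(\cdot,a_i')$ and $\rho=\omega(\cdot,u')$. We may assume $\rho \neq 0$. The ideal $I$ generated by $\rho$ in the lattice $V^\sim$ contains every $x_i$. It is complete for the norm $\inf\{t : t\rho \geq \pm x\}$, and evaluation at any point of $V$ is continuous for this norm. By Kakutani's theorem~\cite{Schaefer}, there is an isometric lattice isomorphism $x \mapsto \hat x$ from $I$ onto $C(X)$, for some compact space $X$.

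For $\varphi \in \C^*$, the element $S\varphi=\sum_i \varphi(a_i)x_i$ of $I$ is positive, since $S\varphi(a)=(\varphi \otimes \omega(a,\cdot))(z) \geq 0$ for $a \in \C$. Choose a finite partition of unity $(\hat\varphi_k)$ and points $p_k \in X$ such that each $x_i$ is close to $\sum_k \hat x_i(p_k)\varphi_k$. Then $\omega(z)=\sum_i x_i(a_i)$ is as close as we wish to
\[ \sum_{i,k} \hat x_i(p_k)\varphi_k(a_i) = \sum_k \widehat{S\varphi_k}(p_k) \geq 0 . \qedhere \]
\end{proof}

Theorem~\ref{thm:violation} is proved in Section~\ref{sec:violation}. Two hyperbolas directly yield the value $2$ in~\eqref{eq:CHSH}, up to small errors. If they cannot yield noticeably more, then upper bounds of $\pm x$ can be interpolated. Iterating the interpolation produces a fan with one extra order relation, and this relation allows a better bilinear form. Section~\ref{sec:lemmas} prepares the proof of Theorem~\ref{thm:hyperbola}, which is given in Section~\ref{sec:hyperbola}. Section~\ref{sec:last} contains the proofs of Proposition~\ref{prop:sharp} and Corollary~\ref{cor:stability}.

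\section{Proof of Theorem~\ref{thm:violation}} \label{sec:violation}

Throughout this section $q=1+\sqrt2$, so that $q+q^{-1}=2\sqrt2$, $q-q^{-1}=2$ and $q^2<6$. Consider the cones
\[ \Pi_0=\{(s,t,\xi) \in \R^3 : |\xi| \leq s,\ |\xi| \leq t\}, \qquad \Pi=\{(s,t,\xi) \in \Pi_0 : t \leq q^2 s\}, \]
and the symmetric bilinear forms
\[ \Omega_\delta\big((s,t,\xi),(s',t',\xi')\big) = st'+ts'+2\xi\xi'+(s-t)\xi'+\xi(s'-t')-\delta(t-\xi)(t'-\xi'). \]
The base of $\Pi_0$ is a square, and $\Omega_0$ is a Popescu--Rohrlich box~\cite{PR}. The base of $\Pi$ is this square with one corner cut off. The idea of gaining from missing corners comes from the blunt square of~\cite{ALPP}.

\begin{lemma} \label{lem:forms}
The form $\Omega_0$ is nonnegative on $\Pi_0 \times \Pi_0$, and $\Omega_{1/6}$ is nonnegative on $\Pi \times \Pi$.
\end{lemma}

\begin{proof}
Pairing $(s',t',\xi')$ under $\Omega_\delta$ with the vectors $(1,0,0)$, $(1,1,1)$ and $(1,1,-1)$ gives
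\[ t'+\xi', \qquad 2(s'+\xi'), \qquad 2(1-\delta)(t'-\xi'), \]
and these are nonnegative on $\Pi_0$. The cone $\Pi_0$ is generated by these three vectors and $(0,1,0)$, which gives $s'-\xi'$ when $\delta=0$. The cone $\Pi$ is generated by the same three vectors and $z_\pm=(1,k,\pm1)$, where $k=q^2$. The values of $\Omega_\delta$ at $(z_+,z_+)$, $(z_+,z_-)$ and $(z_-,z_-)$ are
\[ 4-\delta(k-1)^2, \qquad (k-1)\big(2-\delta(k+1)\big), \qquad 4k-\delta(k+1)^2 . \]
Since $(k-1)^2=4k$, $(k+1)^2=8k$ and $1<k<6$, all three are positive for $\delta=1/6$.
\end{proof}

To a fan $(\sigma,\tau,x)$ and a kite $(f,h,b)$ for $\C$ we attach the data
\[ \bs=(s_1,s_2)=(\sigma(f),\sigma(h)), \qquad \bt=(t_1,t_2)=(\tau(f),\tau(h)), \qquad m=x(b). \]
The vectors $\bs$ and $\bt$ are nonnegative, and~\eqref{eq:basic} shows that $|m| \leq s_1+s_2$ and $|m| \leq t_1+t_2$. Primed letters refer to $\C'$. For $\gamma \geq 1$ we write
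\[ d(\bs)=s_1-s_2, \qquad [\bs,\bt]=2\gamma(s_1+s_2)(t_1+t_2)+d(\bs)d(\bt), \]
and we define
\[ \EE_\delta=[\bs,\bt']+[\bt,\bs']-\delta[\bt,\bt']+m'\,d\big(\bs-(1-\delta)\bt\big)+m\,d\big(\bs'-(1-\delta)\bt'\big)-(2-\delta)mm' . \]

\begin{lemma} \label{lem:E}
Assume that $\beta(\C,\C') \leq 2\gamma$. Then $\EE_0 \geq 0$ for all fans and kites. If moreover $\tau \leq q^2\sigma$ and $\tau' \leq q^2\sigma'$, then $\EE_{1/6} \geq 0$.
\end{lemma}

\begin{proof}
The map $\Lambda=(\sigma,\tau,x) : V \to \R^3$ sends $\C$ into $\Pi_0$, and into $\Pi$ if $\tau \leq q^2\sigma$. The same holds for $\Lambda'$. By Lemma~\ref{lem:forms}, the form $\omega(a,a')=\Omega_\delta(\Lambda a,\Lambda'a')$ is positive, with $\delta=0$ in the first case and $\delta=1/6$ in the second. Put $u=f+h$ and $g=f-h$. Inequality~\eqref{eq:CHSH} for $(a_1,a_2)=(g,b)$ and $(a_1',a_2')=(-g',-b')$ reads
\[ 2\gamma\,\omega(u,u')+\omega(g,g')+\omega(g,b')+\omega(b,g')-\omega(b,b') \geq 0 . \]
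The left-hand side is linear in the nine values of $\sigma,\tau,x$ at $f,h,b$. Replacing $(x,b)$ by $(-x,-b)$ preserves the hypotheses, changes the signs of $x(f)$, $x(h)$, $\sigma(b)$, $\tau(b)$, and fixes the other five values. By averaging, the inequality remains true when these four numbers are replaced by $0$. We do the same for $\C'$. The left-hand side then becomes $\EE_\delta$.
\end{proof}

Let $\bs_0=\frac12(q^{-1},q)$ and $\bt_0=\frac12(q,q^{-1})$. Both vectors have coordinate sum $\sqrt2$, and $d(\bt_0)=-d(\bs_0)=1$. Inequalities between vectors are meant coordinatewise.

\begin{proposition} \label{prop:ineq}
Assume that $\beta(\C,\C') \leq 2\gamma$ and that $\C'$ has the hyperbola property. Then all fans and kites for $\C$ satisfy
\begin{equation} \label{eq:ineq}
x(b) \leq \lambda\big(\sigma(f)+\tau(h)\big)+\mu\big(\sigma(h)+\tau(f)\big), \qquad \text{where } \lambda=\frac{\sqrt2\gamma+1}{2},\ \ \mu=\frac{\sqrt2\gamma-1}{2}.
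\end{equation}
\end{proposition}

\begin{proof}
Fix $c>1$. The hyperbola property with $R=\{q^{-1},q\}$ gives a fan and a kite for $\C'$ with $m'=1$, $\bs' \leq c\bs_0$ and $\bt' \leq c\bt_0$. In $\EE_0$, the coefficients of $s_1',s_2'$ and of $t_1',t_2'$ are respectively
\[ 2\gamma(t_1+t_2) \pm (d(\bt)+m) \qquad \text{and} \qquad 2\gamma(s_1+s_2) \pm (d(\bs)-m), \]
and all four are nonnegative. So $\EE_0 \geq 0$ still holds if we replace $\bs',\bt'$ by $c\bs_0,c\bt_0$. Letting $c \to 1$, we get
\[ 2\sqrt2\gamma(s_1+s_2+t_1+t_2)+2d(\bs)-2d(\bt)-4m \geq 0, \]
which is~\eqref{eq:ineq}.
\end{proof}

The next lemma converts such inequalities into interpolation statements. It is a version of the familiar duality between compatibility and the CHSH inequality~\cite{WPF,Jencova}.

\begin{lemma} \label{lem:interpolation}
Let $\sigma,\tau,x \in V^\sim$ satisfy $x(b) \leq \sigma(f)+\tau(h)$ for every kite $(f,h,b)$. Then there is $\rho \in \C^*$ with $\rho \geq \pm x$, $\rho \leq \sigma$ and $\rho \leq \tau$.
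\end{lemma}

\begin{proof}
For $a \in V$ define
\[ p(a)=\inf\{\sigma(f)+\tau(h)-x(b) : f,h \geq 0,\ f+h-a \geq \pm b\}. \]
The set is nonempty because $\C$ is generating. Adding admissible triples for $a$ and for $-a$ gives a kite, so the hypothesis shows that $p(a)>-\infty$ and $p(0)=0$. Thus $p$ is sublinear, and the Hahn--Banach theorem provides a linear functional $\rho \leq p$. Let $a \in \C$. The triples $(a,0,0)$ and $(0,a,0)$ show that $\rho(a) \leq \sigma(a)$ and $\rho(a) \leq \tau(a)$. The triples $(0,0,\pm a)$, which are admissible for $-a$, show that $\rho(a) \geq \pm x(a)$.
\end{proof}

\begin{proposition} \label{prop:corner}
Assume that $\C$ has the hyperbola property and satisfies~\eqref{eq:ineq} with $\gamma=1+5 \cdot 10^{-5}$. Then there exist a fan and a kite for $\C$ such that
\[ \tau \leq q^2\sigma, \qquad m=1, \qquad \bs \leq 1.04\,\bs_0, \qquad \bt \leq 1.04\,\bt_0 . \]
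\end{proposition}

\begin{proof}
Set $n=80$, $\phi=\pi/(2n)$ and $\theta=1+(2+\sqrt2)(\gamma-1)$. Then $\mu=\theta/(2q)$ and $\lambda \leq \theta q/2$. We also have $\theta\cos\phi<1$, because $\theta<1+1.8 \cdot 10^{-4}$ and $\cos\phi<1-1.9 \cdot 10^{-4}$. Apply Lemma~\ref{lem:interpolation} to $\lambda\sigma+\mu\tau$ and $\mu\sigma+\lambda\tau$. It shows that for every fan $(\sigma,\tau,x)$ there is $\rho \geq \pm x$ with
\begin{equation} \label{eq:step} \rho \leq \tfrac{\theta}{2}\big(q^{j}\sigma+q^{-j}\tau\big) \qquad \text{for both } j=1 \text{ and } j=-1. \end{equation}

Now use the hyperbola property with $R=\{q^{-1},q^{n-1}\}$ and $c=1.0005$. It gives a kite, an element $x$ with $x(b)=1$, and $\alpha,\zeta \geq \pm x$ such that
\[ \alpha(f) \leq \frac{c}{2q}, \qquad \alpha(h) \leq \frac{cq}{2}, \qquad q^{-n}\zeta(f) \leq \frac{c}{2q}, \qquad q^{n}\zeta(h) \leq \frac{cq}{2}. \]
For $0 \leq k \leq n$ and $j=\pm1$, put
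\[ w_{k,j}=q^{jk}\big(\cos(k\phi)\,\alpha+\sin(k\phi)\,q^{-jn}\zeta\big). \]
Then $w_{0,j}=\alpha$ and $w_{n,j}=\zeta$, and for $0<k<n$ we have
\begin{equation} \label{eq:rec} q^{j}w_{k-1,j}+q^{-j}w_{k+1,j}=2\cos(\phi)\,w_{k,j}. \end{equation}

Call $M \geq 1$ \emph{admissible} if for each $k$ there is $\tau_k \geq \pm x$ with $\tau_k \leq Mw_{k,j}$ for both values of $j$. Every large $M$ is admissible: take $\tau_k=\alpha$ for $k<n$ and $\tau_n=\zeta$. If $M$ is admissible, so is $\max(1,M\theta\cos\phi)$. To see this, take $\alpha$ and $\zeta$ at the two ends, and for $0<k<n$ apply~\eqref{eq:step} to the fan $(\tau_{k-1},\tau_{k+1},x)$ and use~\eqref{eq:rec}. Since $\theta\cos\phi<1$, finitely many repetitions show that $M=1$ is admissible.

Let $\tau$ be the corresponding element $\tau_2$, and let $\sigma=\alpha+2\phi\,q^{-n}\zeta$. Then $(\sigma,\tau,x)$ is a fan, and
\[ \tau \leq w_{2,1} \leq q^2\sigma, \qquad \tau \leq w_{2,-1} \leq q^{-2}\big(\alpha+2\phi\,q^{n}\zeta\big). \]
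Evaluate $\sigma$ at $f$ and $h$, the first bound on $\tau$ at $f$, and the second at $h$. We obtain $\bs \leq c(1+2\phi)\bs_0$ and $\bt \leq c(1+2\phi)\bt_0$. Finally, $c(1+2\phi)=1.0005\,(1+\pi/80)<1.04$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:violation}]
We begin with the square, and put $2\gamma=\beta(\C_\square,\C')$. Let $(f,h,b)$ be the basis defining $\C_\square$ and $(f^*,h^*,b^*)$ the dual basis. For the fan $(h^*,f^*,b^*)$, inequality~\eqref{eq:ineq} reads $1 \leq 2\mu$. Hence $\gamma \geq \sqrt2$.

Next, suppose for a contradiction that $\beta(\C,\C') \leq 2\gamma$ with $\gamma=1+5\cdot10^{-5}$. By Proposition~\ref{prop:ineq}, both cones satisfy~\eqref{eq:ineq}. Choose fans and kites for both cones as in Proposition~\ref{prop:corner}, and put $c=1.04$. By Lemma~\ref{lem:E}, $\EE_{1/6} \geq 0$.

We claim that $\EE_{1/6}$ does not decrease when the data are replaced by their upper bounds. The coefficients of $s_1,s_2$ are $2\gamma(t_1'+t_2') \pm (d(\bt')+1)$, which are nonnegative and do not involve $\bs'$. So we may replace $\bs$, and likewise $\bs'$, by $c\bs_0$. After this, the coefficients of $t_1,t_2$ are
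\[ 2\gamma(v_1+v_2) \pm \big(d(\bv)-\tfrac56\big), \qquad \text{where } \bv=c\bs_0-\tfrac16\bt' \geq c\big(\bs_0-\tfrac16\bt_0\big). \]
Since $q^2<6$, the vector $\bv$ is nonnegative, and $v_1+v_2 \geq \frac56\sqrt2\,c>\frac56$. So these coefficients are nonnegative too. We may therefore replace $\bt$, and then $\bt'$, by $c\bt_0$.

Using $[\bs_0,\bt_0]=4\gamma-1$ and $[\bt_0,\bt_0]=4\gamma+1$, we conclude that
\[ 0 \leq 6\,\EE_{1/6} \leq (44\gamma-13)c^2-22c-11 < 33.54-33.88 , \]
a contradiction.
\end{proof}

\begin{remark} \label{rem:shape}
The assumption on $\beta(\C,\C')$ entered only through the proof of Lemma~\ref{lem:E}. The form violating~\eqref{eq:CHSH} can therefore be taken to be $\Omega(\Lambda\,\cdot\,,\Lambda'\cdot\,)$, where $(\Omega,P)$ is either $(\Omega_0,\Pi_0)$ or $(\Omega_{1/6},\Pi)$, and the linear maps $\Lambda,\Lambda'$ send $\C,\C'$ into $P$. In particular it has rank at most $3$.
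\end{remark}

\section{Preparatory lemmata} \label{sec:lemmas}

\subsection{The function $N_x$}

Let $\PP$ be the dual cone of $\C^* \subset V^\sim$, and order the linear functionals on $V^\sim$ by $\PP$. Each $u \in \C$ acts on $V^\sim$ by evaluation, and so defines an element of $\PP$. For $x \in V^\sim$ and $U \in \PP$, set
\[ N_x(U)=\inf\{U(\rho) : \rho \in V^\sim,\ \rho \geq \pm x\}. \]
As a function of $U$, this is finite, nonnegative, increasing, positively homogeneous and superadditive. The following identity is a form of the Riesz--Kantorovich formula.

\begin{lemma} \label{lem:RK}
We have $N_x(U)=\max\{B(x) : U \geq \pm B\}$, where $B$ ranges over the linear functionals on $V^\sim$.
\end{lemma}

\begin{proof}
The inequality $B(x) \leq N_x(U)$ follows from~\eqref{eq:basic}. Conversely, $y \mapsto N_y(U)$ is a seminorm which agrees with $U$ on $\C^*$. By the Hahn--Banach theorem, it dominates a linear functional $B$ with $B(x)=N_x(U)$. This functional satisfies $U \geq \pm B$.
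\end{proof}

\begin{lemma} \label{lem:curvature}
If $\C$ is non-classical, there exist $x \in V^\sim$, vectors $u \geq \pm z$ in $V$, and $\kappa>0$ such that
\[ N_x(u+sz)+N_x(u-sz) \leq 2N_x(u)-2\kappa s^2 \qquad \text{for all } s \in [0,1]. \]
\end{lemma}

\begin{proof}
If $N_x$ is additive on $\C$, it extends to a linear functional on $V$, and this functional is the least upper bound of $x$ and $-x$. If that happens for every $x$, then $V^\sim$ is a lattice. So there are $x \in V^\sim$ and $u_1,u_2 \in \C$ with $N_x(u_1+u_2)>N_x(u_1)+N_x(u_2)$.

The function $\chi(t)=N_x((1-t)u_1+(1+t)u_2)$ is upper semicontinuous on $[-1,1]$, being an infimum of affine functions. Let $\ell$ be the affine function that agrees with $\chi$ at $\pm1$. Then $\chi(0)>\ell(0)$, and we fix $\kappa_0$ with $0<\kappa_0<\chi(0)-\ell(0)$. The function $\chi(t)-\ell(t)+\kappa_0t^2$ is larger at $0$ than at $\pm1$, so it attains its maximum at some $t_0 \in (-1,1)$. Consequently
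\[ \chi(t_0+t)+\chi(t_0-t) \leq 2\chi(t_0)-2\kappa_0t^2 \qquad \text{for } |t| \leq 1-|t_0| . \]
Take $u=(1-t_0)u_1+(1+t_0)u_2$, $z=(1-|t_0|)(u_2-u_1)$ and $\kappa=\kappa_0(1-|t_0|)^2$.
\end{proof}

\subsection{Approximation of kites}

\begin{lemma} \label{lem:density}
Let $F,H \in \PP$ and $F+H \geq \pm B$. Then $(F,H,B)$ can be approximated arbitrarily well, on any finite subset of $V^\sim$, by kites $(f,h,b)$ in $V$.
\end{lemma}

\begin{proof}
The kites form a convex cone. If the conclusion fails, separation in finite dimension yields $\sigma,\tau,x \in V^\sim$ such that $x(b) \leq \sigma(f)+\tau(h)$ for every kite, while $B(x)>F(\sigma)+H(\tau)$. But if $\rho$ is given by Lemma~\ref{lem:interpolation}, then $B(x) \leq (F+H)(\rho) \leq F(\sigma)+H(\tau)$.
\end{proof}

\subsection{Plateaus}

\begin{lemma} \label{lem:plateau}
Given $M \geq 1$, $Q>1$ and $c_0>1$, there is $s \in (0,1/2]$ with the following property. Suppose that $\psi : (0,\infty) \to (0,\infty)$ satisfies
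\begin{equation} \label{eq:lip} \psi(t') \leq \max(t/t',t'/t)\,\psi(t) \qquad \text{for all } t,t'>0, \end{equation}
and that $\psi(s)$ and $\psi(1/s)$ are at most $M\psi(1)$. Then there is $t_0>0$ such that $\psi(t_0t) \leq c_0\psi(t_0)$ for all $t \in [1/Q,Q]$.
\end{lemma}

\begin{proof}
Define $\e>0$ by $Q^\e=c_0$, and choose $s \leq 1/2$ so small that $QM(Qs)^\e<1$. Let $t_0$ maximise the continuous function $\psi(t)e^{-\e|\log t|}$ on $[s,1/s]$. On $[s,Qs] \cup [1/(Qs),1/s]$ this function is at most $QM(Qs)^\e\psi(1)<\psi(1)$, so $t_0$ lies in neither interval. For $t \in [1/Q,Q]$ we therefore have $t_0t \in [s,1/s]$, and maximality gives $\psi(t_0t) \leq e^{\e|\log t|}\psi(t_0) \leq c_0\psi(t_0)$.
\end{proof}

\begin{lemma} \label{lem:plane}
Let $F,H \in \PP$ and $y \in V^\sim$ satisfy $N_y(tF+t^{-1}H) \leq c_0$ for all $t \in [1/Q,Q]$, and let $c>c_0$. Then for every $r \in [2/Q,Q/2]$ there is $\rho \geq \pm y$ with $F(\rho)<cr/2$ and $H(\rho)<c/(2r)$.
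\end{lemma}

\begin{proof}
Otherwise the convex set $\{(F(\rho),H(\rho)) : \rho \geq \pm y\}$ misses the open quadrant $(-\infty,cr/2) \times (-\infty,c/(2r))$. Separating them gives $a,a' \geq 0$, not both zero, such that
\[ N_y(aF+a'H) \geq \tfrac{c}{2}(ar+a'/r). \]
If $Q^{-2}a' \leq a \leq Q^2a'$, the left-hand side is at most $c_0\sqrt{aa'}$, and the right-hand side is at least $c\sqrt{aa'}$. If $a>Q^2a'$, the left-hand side is at most $N_y(aF+aQ^{-2}H) \leq c_0a/Q$, and the right-hand side is at least $ca/Q$. The remaining case is symmetric. Each case contradicts $c>c_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hyperbola}} \label{sec:hyperbola}

One direction is Remark~\ref{rem:violation}. For the other, let $\C$ be non-classical, and fix a finite set $R \subset (0,\infty)$ and $c>1$. Choose $c_0 \in (1,c)$ and $Q>2$ with $R \subset [2/Q,Q/2]$. Let $x,u,z,\kappa$ be given by Lemma~\ref{lem:curvature}, and put
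\[ M=\max\big(1,\,8N_x(u)/\kappa\big). \]
Let $s \in (0,1/2]$ be the number associated with $M,Q,c_0$ by Lemma~\ref{lem:plateau}.

The functional that witnesses the hyperbola property will be a multiple of the difference of two nearly optimal upper bounds of $\pm x$. By Lemma~\ref{lem:curvature}, there are $\rho_1,\rho_2 \geq \pm x$ such that
\begin{equation} \label{eq:near} \rho_1(u+sz)+\rho_2(u-sz) \leq 2N_x(u)-\kappa s^2 . \end{equation}
Set
\[ \bar\rho=\tfrac12(\rho_1+\rho_2), \qquad y=\tfrac12(\rho_2-\rho_1), \qquad \eta=\bar\rho(u)-N_x(u) \geq 0 . \]
The left-hand side of~\eqref{eq:near} equals $2\bar\rho(u)-2s\,y(z)$. Since $u \geq \pm z$, it follows that
\begin{equation} \label{eq:lower} N_y(u) \geq y(z) \geq \frac{\eta}{s}+\frac{\kappa s}{2}. \end{equation}
Since $s \leq 1/2$, we have $u \leq 2(u \pm sz)$, so~\eqref{eq:near} also gives $\bar\rho(u) \leq 2N_x(u)$. As $\bar\rho \geq \pm x$, we deduce that
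\begin{equation} \label{eq:size} (\bar\rho \pm x)(u) \leq 4N_x(u). \end{equation}

The key observation is that the roles of $x$ and $y$ can be exchanged. The four inequalities $\rho_1,\rho_2 \geq \pm x$ say precisely that
\[ \bar\rho+x \geq \pm y \qquad \text{and} \qquad \bar\rho-x \geq \pm y . \]
We now split $u$ into two parts, each of which nearly annihilates one of these two upper bounds. By Lemma~\ref{lem:RK}, there is $B_0$ with $u \geq \pm B_0$ and $B_0(x)=N_x(u)$. The elements $F=\frac12(u-B_0)$ and $H=\frac12(u+B_0)$ of $\PP$ satisfy $F+H=u$ and
\begin{equation} \label{eq:slack} F(\bar\rho+x)+H(\bar\rho-x)=\bar\rho(u)-B_0(x)=\eta , \end{equation}
where both terms on the left are nonnegative.

Consider the function $\psi(t)=N_y(tF+t^{-1}H)$. It satisfies~\eqref{eq:lip}, because $N_y$ is increasing and homogeneous. It is positive, because $\psi(1)=N_y(u)>0$. Test $\psi(1/s)$ with $\bar\rho+x$, and $\psi(s)$ with $\bar\rho-x$. By~\eqref{eq:slack}, \eqref{eq:size} and~\eqref{eq:lower}, we obtain
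\[ \max\big(\psi(s),\psi(1/s)\big) \leq \frac{\eta}{s}+4sN_x(u) \leq M\Big(\frac{\eta}{s}+\frac{\kappa s}{2}\Big) \leq M\psi(1). \]
Let $t_0$ be given by Lemma~\ref{lem:plateau}. After replacing $F$, $H$ and $y$ by $t_0F$, $H/t_0$ and $y/\psi(t_0)$, we have
\[ N_y(F+H)=1 \qquad \text{and} \qquad N_y(tF+t^{-1}H) \leq c_0 \quad \text{for all } t \in [1/Q,Q]. \]

Lemma~\ref{lem:RK} now gives $B$ with $F+H \geq \pm B$ and $B(y)=1$. For each $r \in R$, Lemma~\ref{lem:plane} gives $\rho_r \geq \pm y$ with $F(\rho_r)<cr/2$ and $H(\rho_r)<c/(2r)$. By Lemma~\ref{lem:density}, we can approximate $(F,H,B)$ on the finite set $\{y\} \cup \{\rho_r : r \in R\}$ by a kite $(f,h,b)$ in $V$. Divide this kite by $y(b)$, which is close to $1$. If the approximation is good enough, the strict inequalities persist, so that
\[ y(b)=1, \qquad \rho_r(f)<\frac{cr}{2}, \qquad \rho_r(h)<\frac{c}{2r} \qquad \text{for all } r \in R. \]
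Thus $\C$ has the hyperbola property. \qed

\section{Sharpness and stability} \label{sec:last}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Write $\mathcal{L}=\{(t,v) \in \R \times \R^2 : |v| \leq t\}$, and let $u \geq \pm a_1, \pm a_2$ for this cone. We first establish~\eqref{eq:compat}. If $u$ lies on the boundary, then $a_1$ and $a_2$ are multiples of $u$, and $\beta=2$ works. Otherwise, after applying an automorphism of $\mathcal{L}$, we have $u=(1,0)$ and
\[ a_i=t_iu+(1-|t_i|)(0,v_i), \qquad |t_i| \leq 1, \quad |v_i| \leq 1 . \]
If $a_1=\pm u$, then~\eqref{eq:compat} holds with $\beta=2$ and $\{p_1,p_2\}=\{u+a_2,u-a_2\}$, and similarly if $a_2=\pm u$. If $t_1=t_2=0$, we can take $p_1=|v_1+v_2|u$ and $p_2=|v_1-v_2|u$. By convexity, \eqref{eq:compat} holds in general with
\begin{equation} \label{eq:disc} \beta=2+(1-|t_1|)(1-|t_2|)\big(|v_1+v_2|+|v_1-v_2|-2\big) \leq 2\sqrt2 . \end{equation}
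Since~\eqref{eq:compat} implies~\eqref{eq:CHSH}, the first assertion follows.

Now let $\C$ be generated by the vectors $e_k=(1,\cos\frac{2\pi k}{5},\sin\frac{2\pi k}{5})$, $k \in \mathbf{Z}/5\mathbf{Z}$. They satisfy $e_{k+3}-e_k=\varphi(e_{k+2}-e_{k+1})$, where $\varphi=(1+\sqrt5)/2$. As $\mathcal{L}$ is self-dual, every positive form can be written as $\langle T\,\cdot\,,\cdot\,\rangle$ with $T(\C) \subset \mathcal{L}$.

Suppose that $\beta(\C,\mathcal{L})=2\sqrt2$. We apply~\eqref{eq:disc} to the triples $(Tu,Ta_1,Ta_2)$ along a maximising sequence, and pass to a subsequence. This yields maps $T_n$ and an orthonormal basis $(v_1,v_2)$ such that $T_n(\C) \subset \mathcal{L}$ contains points converging to the four vectors $(1,\pm v_1)$, $(1,\pm v_2)$. In particular $T_n$ is invertible for large $n$. These four vectors span exposed rays of $\mathcal{L}$, so each of these rays is a limit of extreme rays of $T_n(\C)$. After relabelling and passing to a further subsequence, the extreme rays involved are those through $T_ne_1,\dots,T_ne_4$.

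The vectors $e_1,\dots,e_4$ satisfy $e_4+\varphi e_2=e_1+\varphi e_3$, and the four limit vectors satisfy only one linear relation up to scale. Hence, up to signs and order of $v_1,v_2$, suitable positive multiples of $T_n$ converge to a map $T$ with
\[ Te_4=(1,v_1), \qquad \varphi Te_2=(1,-v_1), \qquad Te_1=(1,v_2), \qquad \varphi Te_3=(1,-v_2). \]
Then $Te_5=T(e_2+\varphi e_4-\varphi e_3)=(\sqrt5-1,\,v_1+v_2)$. This vector is not in $\mathcal{L}$, since $\sqrt5-1<\sqrt2$, and this contradicts $T(\C) \subset \mathcal{L}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stability}]
Suppose that $\nu(K_n),\nu(K_n') \geq \nu_0$ and $E(K_n,K_n') \to 0$. Fix a free ultrafilter on the integers; limits in $n$ and the words `almost all' refer to it. Let $V$ be the space of bounded sequences $a=(a_n)$ with $a_n \in A(K_n)$, and let $\C$ consist of those with $a_n \geq 0$ for almost all $n$. Define $\C' \subset V'$ in the same way. Nearly optimal kites and fans for $\nu(K_n)$ are bounded, and in the limit they violate~\eqref{eq:classical}. So $\C$ is non-classical, and so is $\C'$.

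By Theorem~\ref{thm:gap} and Remark~\ref{rem:shape}, some form $\Omega(\Lambda\,\cdot\,,\Lambda'\cdot\,)$ is negative on a tensor
\[ w=2u \otimes u'-a_1 \otimes (a_1'+a_2')-a_2 \otimes (a_1'-a_2'), \qquad u \geq \pm a_i, \quad u' \geq \pm a_i' . \]
Here $\Lambda$ and $\Lambda'$ map $\C$ and $\C'$ into a proper polyhedral cone $P \subset \R^3$, and $\Omega \geq 0$ on $P \times P$. The coordinates $w_n$ of $w$ are uniformly bounded functions on $K_n \times K_n'$, nonnegative for almost all $n$.

We claim that $\Lambda$ is a pointwise limit of maps $a \mapsto \lim_n \Lambda_n(a_n)$, where $(\Lambda_n)$ is a bounded sequence of linear maps sending $A(K_n)^+$ into $P$. Granting this for both $\Lambda$ and $\Lambda'$, we obtain positive forms $\omega_n=\Omega(\Lambda_n\,\cdot\,,\Lambda_n'\cdot\,)$ with $\omega_n(1,1)$ bounded and $\lim_n \omega_n(w_n)<0$. This is impossible, since for almost all $n$
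\[ -\omega_n(w_n) \leq E(K_n,K_n')\,\omega_n(1,1)\,\|w_n\|_\infty , \]
and the right-hand side tends to $0$.

It remains to prove the claim. The maps in question form a convex cone. If the claim fails, separation gives $z \in (\R^3)^* \otimes V$ with $\langle \Lambda,z \rangle<0$ and $\lim_n \langle \Lambda_n,z_n \rangle \geq 0$ for all sequences $(\Lambda_n)$ as above. Let $\pi_1,\dots,\pi_k$ be nonzero generators of $P^*$. The tensor $e=\sum_j \pi_j \otimes 1$ is an order unit for $P^* \tmin A(K_n)^+$. The dual of this cone is the set of maps sending $A(K_n)^+$ into $P$, and the maps normalised by $\langle \Lambda_n,e \rangle=1$ are bounded uniformly in $n$.

Fix $\e>0$. For almost all $n$, the tensor $z_n+\e e$ is strictly positive on every normalised map. By the Hahn--Banach theorem, it then equals $\sum_j \pi_j \otimes g_{j,n}$ for some $g_{j,n} \in A(K_n)^+$. Evaluating the first factor at an interior point of $P$ shows that the $g_{j,n}$ are uniformly bounded. Moreover, $\Lambda$ vanishes on sequences that are zero for almost all $n$, because $P$ contains no line. Hence $\langle \Lambda,z+\e e \rangle \geq 0$, and letting $\e \to 0$ gives a contradiction.
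\end{proof}

\begin{thebibliography}{99}
\bibitem{Plavala} M.~Pl\'avala. All measurements in a probabilistic theory are compatible if and only if the state space is a simplex. \emph{Phys. Rev. A} 94:042108, 2016.
\end{thebibliography}

\end{document}
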